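# Singular and maximal Radon transforms near $L^1$: the sharp Orlicz classes

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

§0. Introduction

Part 1. Statements and preliminaries (§§1–2)

Part 2. Geometric constructions (§§3–5)

Part 3. Analytic theory (§§6–11)

Part 4. Appendix (§12)

## 0. Introduction

Our object is to find out how close to $L^1$ the theory of singular and maximal Radon transforms can be carried. Let $\gamma(x,t)=\gamma_t(x)$ be a smooth map from a neighborhood of $(x_0,0)\in\mathbb R^n\times\mathbb R^k$ to $\mathbb R^n$, with $\gamma_0(x)=x$, and put
$$Tf(x)=\psi(x)\,\mathrm{pv}\!\int_{|t|\le a}f(\gamma_t(x))K(t)\,dt,\qquad Mf(x)=\psi(x)\sup_{0<r<a}r^{-k}\int_{|t|\le r}|f(\gamma_t(x))|\,dt .$$
Christ, Nagel, Stein and Wainger [3] proved that both operators are bounded on $L^p$, $1<p<\infty$, under a curvature condition $(\mathcal C)$. Our results, stated precisely in Section 1, are these.

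(i) Under $(\mathcal C)$ both operators map $L\log L$ to weak $L^1$. For $1\le k<n$, no larger Orlicz class serves for all $\gamma$. This is the exact endpoint form of the theorems of [3].

(ii) For *every* family of submanifolds of positive codimension satisfying $(\mathcal C)$, neither operator maps an Orlicz class larger than $L\log\log L$ to weak $L^1$. In particular neither is of weak type $(1,1)$.

(iii) The class $L\log\log L$ is attained for translates of any curve of finite type in $\mathbb R^n$, such as $(t,t^2,\dots,t^n)$. It is also attained for every real-analytic family of plane curves satisfying $(\mathcal C)$.

*Background.* Christ and Stein [4] proved the $L\log L$ estimate for $(t,\dots,t^n)$. For $n\ge3$ we know of no later improvement in the Orlicz scale. Seeger, Tao and Wright [11] reached $L\log\log L$ for convolution operators associated to hypersurfaces whose Gaussian curvature does not vanish to infinite order, the parabola among them.

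In the negative direction, Hu, Shi and Zhou [6] recently showed that the Hilbert transform along the parabola is not of weak type $(1,1)$. Their main theorem does not bound the height of the examples, although their construction has the same order of depth as ours. Lai and Liu [9] disproved the weak type $(1,1)$ estimate for the lacunary spherical maximal function. Statement (ii) shows in particular that the theorem of [11] is sharp for the parabola, for both operators.

*Methods used.* For (ii) we combine a support bound with a second moment bound for a family of lines, a strategy also used in [6] and [9]. Our lines are explicit. They come from Keich's form [7] of the Perron tree, with the points of concurrency spaced unevenly.

The upper bound in (i) is the argument of [4], run with the estimates of [3]. The new point is its sharpness, which comes from perturbations of $\gamma$ that vanish to infinite order.

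For (iii) we use a two-parameter stopping time of the kind introduced by Christ [2], and we sum about $\log\log|f|$ scales in $L^1$, as in [11]. The use of sharp $L^q$ Sobolev regularity in such an argument is due to Seeger and Wright [12], who treated Hardy spaces. For curves in $\mathbb R^n$ that regularity is a theorem of Ko, Lee and Oh [8]. For variable plane curves we replace cubes by balls in a metric that measures the distance between curves.

*Organization of the paper.* Part 1 contains the statements and the results we quote. The counterexamples are in Part 2 and the positive results in Part 3. An appendix supplies a uniformity statement needed in Section 8.

## Part 1. Statements and preliminaries

### 1. Statements

As in [3], $K\in C^1(\mathbb R^k\setminus\{0\})$ is homogeneous of degree $-k$ with mean zero on the unit sphere. The cutoff $\psi\ge0$ is smooth and supported sufficiently near $x_0$, and $a$ is sufficiently small. We always assume $K\not\equiv0$ and $\psi(x_0)>0$.

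Define vector fields $Y_j(\cdot,t)$ and their Taylor coefficients by
$$Y_j(\gamma_t(x),t)=\partial_{t_j}\gamma(x,t),\qquad Y_{\alpha,j}=\partial_t^\alpha Y_j(\cdot,0).$$
Condition $(\mathcal C)$ says that the $Y_{\alpha,j}$ and their iterated commutators span $\mathbb R^n$ at $x_0$ [3, Proposition 9.6]. We say that $\gamma$ has *rank $k$* if $\partial_t\gamma(x_0,0)$ does.

*Definition.* Let $\phi:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing. An operator $S$ is of *weak type $L\phi(L)$* if for some $C$,
$$|\{|Sf|>\alpha\}|\le C\int\frac{|f|}{\alpha}\,\phi\Big(\frac{C|f|}{\alpha}\Big)\qquad\text{for all } f\in C_0^\infty,\ \alpha>0. \tag{1.1}$$
The cases $\phi(u)=\log(e+u)$ and $\phi(u)=\log\log(e^e+u)$ are called $L\log L$ and $L\log\log L$.

**THEOREM 1.1.** (a) *If $\gamma$ satisfies $(\mathcal C)$, then $T$ and $M$ are of weak type $L\log L$.*

(b) *Let $1\le k<n$ and $\liminf_{u\to\infty}\phi(u)/\log u=0$. There is a smooth $\gamma$ of rank $k$, satisfying $(\mathcal C)$, for which neither $M$ nor any of the operators $T$ is of weak type $L\phi(L)$.*

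**THEOREM 1.2.** *Let $\gamma$ have rank $k<n$ and satisfy $(\mathcal C)$. If $T$ or $M$ is of weak type $L\phi(L)$, then*
$$\liminf_{u\to\infty}\frac{\phi(u)}{\log\log u}>0. \tag{1.2}$$

**THEOREM 1.3.** *Let $k=1$ and let $\gamma$ satisfy $(\mathcal C)$. Then $T$ and $M$ are of weak type $L\log\log L$ in each of the following cases:*

(a) *$n\ge2$ and $\gamma(x,t)=x-\Gamma(t)$ with $\Gamma$ smooth;*

(b) *$n=2$ and $\gamma$ is real-analytic and of rank one.*

Thus for the families of rank one in Theorem 1.3, the inequality (1.1) holds if and only if (1.2) does.

### 2. Results used

We write $A\lesssim B$ for $A\le CB$. The letters $c,\varepsilon$ denote small positive constants, and an operator norm without subscript is taken on $L^2$. Besides the theory of [3], we use three facts.

*Sublevel sets.* Let $\mathcal K$ be a compact set of nonzero polynomials of degree at most $m$, and $B$ a ball. If a real function $F$ is close enough in $C^{m+1}(2B)$ to a member of $\mathcal K$, then
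$$|\{z\in B:|F(z)|\le\varrho\}|\lesssim\varrho^{c}. \tag{2.1}$$
Indeed, $B$ is covered by boundedly many balls, on each of which some derivative of $F$ of order at most $m$ is bounded below. Then [3, Lemma 7.3] applies.

*Uniform finiteness* (Gabrielov; see [5]). Consider a family of subsets of $\mathbb R$, depending on finitely many real parameters. Suppose it is defined by finitely many inequalities, Boolean operations and quantifiers, starting from polynomials and restrictions of analytic functions to compact boxes. Then its members have a uniformly bounded number of connected components.

*Regularity of averages over curves.* Fix $q=2n$. For a finite measure $\mu$ let $\|\mu\|_*$ be the best constant in
$$\|\mu*g(\cdot+z)-\mu*g\|_q\le\|\mu\|_*\,|z|^{1/q}\|g\|_q,\qquad z\in\mathbb R^n.$$
Call a smooth curve $\Gamma$ nondegenerate if $\det(\Gamma',\dots,\Gamma^{(n)})\neq0$. For such a curve and any $\chi\in C_0^\infty$,
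$$\|\Gamma_*(\chi\,dt)\|_*<\infty. \tag{2.2}$$
For $n=2$ this follows from van der Corput's lemma and interpolation with $L^\infty$. For $n\ge3$ it follows from [8, Theorem 1.1], which states that convolution with this measure maps $L^q$ to $L^q_{1/q}$ when $2(n-1)<q<\infty$. See [10] and [1] for the earlier work in dimensions three and four.

## Part 2. Geometric constructions

### 3. A family of lines

Fix $\beta>0$, put $\theta=1/(1+\beta)$, and let $L$ be a large integer. Set $w=2^{-L}$ and $\sigma_i=(i/L)^\theta$. For $\omega\in\{0,1\}^L$ define
$$U_\omega=\sum_{i=1}^L\omega_i2^{-i},\qquad V_\omega=\sum_{i=1}^L\omega_i2^{-i}\sigma_i,$$
and let
$$g(\sigma,u)=\#\{\omega:\ |u+\sigma U_\omega-V_\omega|\le w/2\}.$$

**LEMMA 3.1.** *If $L^{-\theta/2}\le\rho\le L^{-\theta/4}$, then*
$$|\{(\sigma,u)\in[\rho,2\rho]\times[-2,2]:\ g(\sigma,u)\ge cL\rho^\beta\}|\gtrsim\rho^{1-\beta}/L .$$

*Proof.* Put $H=L\rho^\beta$, so that $L^{1/2}\le\rho H\le L^{3/4}$. For $\sigma\in[\rho,2\rho]$ the function $g(\sigma,\cdot)$ is supported in $[-2,2]$ and has integral $1$. Concavity gives $\sigma_l-\sigma_i\le(l-i)\sigma_i/i$ for $l>i$, whence
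$$\sum_{l>i}2^{-l}(\sigma_l-\sigma_i)\le2^{1-i}\sigma_i/i. \tag{3.1}$$

We first bound the support. Choose $m$ with $\sigma_m\le\sigma<\sigma_{m+1}$. Then $m\approx\rho H$ and $\sigma_m/m\approx1/H$. Once $\omega_1,\dots,\omega_m$ are fixed, (3.1) confines
$$V_\omega-\sigma U_\omega=\sum_i\omega_i2^{-i}(\sigma_i-\sigma)$$
to an interval of length $O(2^{-m}/H)$. Therefore
$$|\operatorname{supp}g(\sigma,\cdot)|\lesssim H^{-1}+2^mw\lesssim H^{-1}. \tag{3.2}$$

Next we show that
$$\int_\rho^{2\rho}\!\int g^2\,du\,d\sigma\lesssim\rho H. \tag{3.3}$$
The diagonal terms contribute $\rho$. Suppose $\omega,\omega'$ first differ in place $i$, and $U_\omega-U_{\omega'}=\nu w$ with $1\le\nu<2^{L-i+1}$. For given $(i,\nu)$ there are at most $2^{i-1}\nu$ such pairs. The two strips belonging to a pair meet in a set of area $w/\nu$. Counting both orders, each $(i,\nu)$ contributes at most $2^iw$, and so each $i$ contributes at most $2$. The indices with $\sigma_i\le4\rho$ therefore contribute $O(\rho H)$.

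If $\sigma_i>4\rho$ and the strips meet at some $\sigma\le2\rho$, then (3.1) gives
$$\tfrac12\sigma_i\,\nu w\le(\sigma_i-\sigma)\nu w\le w+2^{1-i}\sigma_i/i.$$
This bounds $\nu$, and the contribution of $i$ is at most $2^{i+1-L}/\sigma_i+4/i$. Since $\sigma_i\ge i/L$, the sum of these terms is $O(\log L)$. This proves (3.3).

By (3.2), the set where $g\ge cH$ carries at least half of the total mass $\rho$, if $c$ is small. By (3.3) and the Cauchy–Schwarz inequality its measure is $\gtrsim\rho/H$. □

### 4. Proof of Theorem 1.2

Let $\mathcal V$ be the $k$-plane field spanned by the $Y_j(\cdot,0)$. We claim that arbitrarily near $x_0$ there is a point $y_0$ at which some $Y_{\alpha,j}$ is not in $\mathcal V$.

The fields $\partial_{t_j}+Y_j$ commute, being the images of the $\partial_{t_j}$ under $(x,t)\mapsto(\gamma_t(x),t)$. Hence $[Y_i,Y_j]=\partial_{t_j}Y_i-\partial_{t_i}Y_j$. If all $Y_{\alpha,j}$ were sections of $\mathcal V$ near $x_0$, this identity at $t=0$ would make $\mathcal V$ involutive. All iterated commutators would then lie in $\mathcal V$, contradicting $(\mathcal C)$.

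Fix such a $y_0$ with $\psi(y_0)>0$. Choose affine coordinates $y=(y',y'')\in\mathbb R^k\times\mathbb R^{n-k}$ with $y_0=0$ and $\mathcal V(0)=\mathbb R^k\times\{0\}$. The map
$$(t,z)\mapsto x(t,z)=\gamma_t^{-1}(0,z),\qquad z\in\mathbb R^{n-k},$$
is a diffeomorphism near the origin. For $x=x(t,z)$, the manifold $s\mapsto\gamma(x,s)$ passes through $(0,z)$ at $s=t$. Near that point it is a graph
$$y''=z+B(t)y'+O(|y'|^2+|z||y'|), \tag{4.1}$$
on which $ds\approx dy'$.

The tangent plane at $0$ of the graph with $z=0$ is spanned by the $Y_j(0,t)$, so $Y_j''(0,t)=B(t)Y_j'(0,t)$. It follows that $B(0)=0$ and that $B$ does not vanish to infinite order. After permuting coordinates, the entry $b=B_{11}$ has a nonzero leading homogeneous part $P$, of some degree $d\ge1$.

Choose a direction in which neither $P$ nor $K$ vanishes. After changing the sign of $y_1''$ if necessary, and multiplying $K$ by a constant, we have $P(t)\gtrsim|t|^d$ and $\operatorname{Re}K(t)\gtrsim|t|^{-k}$ in a cone about that direction. Let $\Sigma$ be a strictly smaller cone, and put $\beta=k/d$. For small $t\in\Sigma$ we may use $\sigma=b(t)$ and $t/|t|$ as coordinates. Then
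$$|t|^k\approx\sigma^\beta,\qquad dt\approx\sigma^{\beta-1}\,d\sigma\,d(t/|t|). \tag{4.2}$$

With the notation of Section 3 and a large constant $C$, let $R_\omega$ be the set where
$$|y'-wU_\omega e_1|\le w^2,\qquad|y_1''-wV_\omega|\le Cw^2,\qquad|y_i''|\le Cw\quad(i\ge2).$$
Let $f=\sum_\omega f_\omega$, where $0\le f_\omega\le1$ is smooth, equals $1$ on $R_\omega$, and is supported in the double of $R_\omega$. Then
$$\|f\|_\infty\le w^{-1},\qquad\|f\|_1\lesssim w^{n+k}. \tag{4.3}$$

Take $x=x(t,z)$, where $t\in\Sigma$ and $b(t)\in[\rho,2\rho]$ with $\rho$ as in Lemma 3.1. Assume $z_1=wu$ with $|u|\le2$, and $|z_i|\le w$ for $i\ge2$. If $\omega$ is counted by $g(b(t),u)$, then by (4.1) the part of the graph above $|y'-wU_\omega e_1|\le w^2$ lies in $R_\omega$. Thus
$$\int f(\gamma(x,s))\,ds\gtrsim w^{2k}g(b(t),u).$$
The integrand vanishes unless $|s-t|\lesssim w$, and $w$ is much smaller than $|t|$. There is therefore no cancellation in $Tf(x)$, and
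$$\min(Mf(x),|Tf(x)|)\gtrsim\rho^{-\beta}w^{2k}g(b(t),u).$$

By Lemma 3.1 and (4.2), the right side is $\gtrsim Lw^{2k}$ on a set of $x$ of measure $\gtrsim w^{n-k}/L$. These sets are essentially disjoint as $\rho$ runs over the admissible powers of $2$, whose number is comparable to $\log L$. Hence
$$|\{\min(Mf,|Tf|)>cLw^{2k}\}|\gtrsim w^{n-k}\,\frac{\log L}{L}. \tag{4.4}$$
Now (1.1), (4.3) and (4.4) give $\log L\lesssim\phi(C2^{(2k+1)L})$ for every large $L$. Since $\phi$ is nondecreasing, (1.2) follows. □

### 5. Flat perturbations; proof of Theorem 1.1(b)

By the hypothesis on $\phi$ we can choose positive integers $J_\nu$ with
$$J_{\nu+1}\ge3J_\nu+3,\qquad\phi(2^{2k\nu J_\nu})\le J_\nu/\nu. \tag{5.1}$$
Let $\chi\in C_0^\infty(\mathbb R^k)$ equal $1$ for $|t|\le1$ and vanish for $|t|\ge2$. Put
$$b(t)=|t|^{-k}\sum_\nu2^{-\nu J_\nu}\big[\chi(2^{J_\nu}t)-\chi(2^{2J_\nu+1}t)\big].$$
The terms have disjoint supports. The derivatives of order $m$ of the $\nu$th term are $O(2^{-(\nu-2k-2m)J_\nu})$. Hence $b$ is smooth and vanishes to infinite order at $0$.

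Take $x_0=0$ and define $\gamma(x,t)=(y',y'')$ by
$$y'=x'+t,\qquad y''=x''+y_1\big(b(x')-b(y')\big)e_1+y_1^2\,(t_1,t_1^2,\dots,t_1^{n-k}),$$
where $y_1=x_1+t_1$. This map has rank $k$.

Condition $(\mathcal C)$ depends only on the Taylor series of $\gamma$ at the origin, so in checking it we may delete $b$. Then $Y_j=\partial_{y_j}$ for $2\le j\le k$, and
$$Y_1=\partial_{y_1}+\sum_{i=1}^{n-k}\big(2y_1t_1^i+iy_1^2t_1^{i-1}\big)\partial_{y_i''}.$$
If $Z_i$ is the coefficient of $t_1^i$ in $Y_1$, then at the origin $Z_0=\partial_{y_1}$ and $[Z_0,Z_i]=2\partial_{y_i''}$. So $(\mathcal C)$ holds.

Fix a large $\nu$, and write $J=J_\nu$ and $\delta=2^{-\nu J}$. Let $0\le f\le1$ be smooth, equal to $1$ on the box
$$|y_j'|\le\delta\quad(j\le k),\qquad|y_1''|\le3\delta^2,\qquad|y_i''|\le2\delta\quad(i\ge2),$$
and supported in its double. Then $\|f\|_1\lesssim\delta^{n+1}$.

Choose a cone $\Sigma$ adapted to $K$ as in Section 4. Let $Z$ consist of the $x$ with
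$$-x'\in\Sigma,\qquad2^{-2J}\le|x'|\le2^{-J},\qquad|x_1''|\le\tfrac12\delta\,b(x'),\qquad|x_i''|\le\delta\quad(i\ge2).$$
On $Z$ we have $b(x')=\delta|x'|^{-k}\ge2\delta$. In particular $|Z|\approx J\delta^{n-k+1}$.

Let $x\in Z$, and suppose that
$$|y_1+x_1''/b(x')|\le\delta^2/b(x'),\qquad|y_j'|\le\delta\quad(2\le j\le k).$$
Then $|y_1|\le\delta$, and $|b(y')|\le\delta$ because $b$ is flat. Hence $f(\gamma(x,t))=1$. These values of $t$ form a set of measure $\gtrsim\delta^k|x'|^k$.

Moreover $f(\gamma(x,t))=0$ unless $t=-x'+O(\delta)$, and $\delta$ is much smaller than $|x'|$. Consequently both $Mf$ and $|Tf|$ are $\gtrsim\delta^k$ on $Z$. The inequality (1.1) would give $J_\nu\lesssim\phi(C2^{k\nu J_\nu})$, which contradicts (5.1) for large $\nu$. □

## Part 3. Analytic theory

In proving (1.1) we may take $\alpha=1$. Terms that are bounded on $L^1$ may be discarded.

### 6. The $L\log L$ estimate

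The lifting in [3, §11] replaces $f(x)$ by $\eta(z)f(x)$, for a fixed cutoff $\eta$, and reproduces $Tf(x)$ and $Mf(x)$ for $z$ near $0$. It therefore suffices to prove Theorem 1.1(a) in the lifted setting. There we have the following from [3].

There is a quasi-distance $d$ with doubling balls, and $d(x,\gamma_t(x))\lesssim|t|$ [3, §5 and Lemma 13.3]. Up to terms bounded on $L^1$, we have $T=\sum_{j\ge0}T_j$ and $Mf\lesssim\sup_jA_j|f|$. The operators $T_j,A_j$ involve only $|t|\lesssim2^{-j}$ and are uniformly bounded on every $L^p$. There are approximate identities $S_j$ whose kernels are supported, and Hölder continuous, at scale $2^{-j}$ [3, Proposition 16.1]. Finally, by [3, (17.3), (17.5) and §19],
$$\|T_j^*T_i\|\lesssim2^{-\varepsilon|i-j|},\qquad\|T_j(I-S_{j+\nu})\|+\|A_j(I-S_{j+\nu})\|\lesssim2^{-\varepsilon\nu}. \tag{6.1}$$

We may assume that $f$ is supported near $x_0$. We may also assume that $\|f\|_1$ is small, since $\psi$ has compact support. The Calderón–Zygmund decomposition [13, Ch. I, §4] gives disjoint sets $Q$ with
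$$\int_Q|f|\lesssim|Q|,\qquad\sum|Q|\lesssim\|f\|_1,\qquad|f|\lesssim1\ \text{ off }\textstyle\bigcup Q.$$
Each $Q$ lies in a ball of radius $2^{-i(Q)}$ and of comparable measure. Let
$$\beta_ih=\sum_{i(Q)=i}(h-h_Q)1_Q,$$
where $h_Q$ is the mean of $h$ on $Q$. The $\beta_i$ are mutually orthogonal projections.

For $\nu\le s$, Hölder continuity gives $\|S_{j+\nu}\beta_{j+s}\|_{1\to1}\lesssim2^{-\varepsilon(s-\nu)}$. Interpolate with $L^\infty$, take $\nu=\lfloor s/2\rfloor$, and use (6.1). After decreasing $\varepsilon$ we obtain
$$\|T_j\beta_{j+s}\|+\|A_j\beta_{j+s}\|\lesssim2^{-\varepsilon s}. \tag{6.2}$$

The function $f-\sum\beta_if$ is handled by the $L^2$ theorem. The terms $T_j\beta_if$ with $j\ge i$ are all supported in one set of measure $O(\|f\|_1)$. There remains $\sum_{s\ge1}\sum_jT_j\beta_{j+s}f$.

Let $f_s=f1_{\{|f|\le2^{\varepsilon s}\}}$. Then
$$\sum_{s,j}\|T_j\beta_{j+s}(f-f_s)\|_1\lesssim\sum_s\int_{|f|>2^{\varepsilon s}}|f|\lesssim\int|f|\log(e+|f|).$$
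By (6.1) and (6.2),
$$\Big\|\sum_jT_j\beta_{j+s}f_s\Big\|_2^2\lesssim\sum_{\mu\in\mathbb Z}\min(2^{-2\varepsilon s},2^{-\varepsilon|\mu|})\,\|f_s\|_2^2\lesssim s2^{-\varepsilon s}\|f\|_1 .$$
Summing the $L^2$ norms over $s$ and applying Chebyshev's inequality proves the assertion for $T$. For $M$, take $f\ge0$. Bound the supremum over $j$ by an $\ell^1$ sum in the first estimate and by an $\ell^2$ sum in the second. □

### 7. Reduction of Theorem 1.3 to a single scale

From now on $k=1$ and $x_0=0$. Choose smooth functions $K_0$ and $\zeta$, supported where $1/2\le|t|\le2$, with $K_0$ odd, $\zeta\ge0$, $\sum_j2^jK_0(2^jt)=K(t)$ and $\sum_j\zeta(2^jt)=1$. Put
$$T_jf(x)=\psi(x)\int f(\gamma(x,2^{-j}t))K_0(t)\,dt,$$
and define $A_j$ in the same way with $\zeta$ in place of $K_0$.

Fix a large $j_0$. All indices $i,j$ below are at least $j_0$. It is enough to estimate $\sup_jA_j|f|$ and the partial sums $\mathcal T=\sum_{j_0\le j\le j_1}T_j$, uniformly in $j_1$. Both are uniformly bounded on $L^2$ by [3, §§11, 14, 19].

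Let $\Omega$ be a cube containing $\operatorname{supp}\psi$ in its interior. Suppose we have nested partitions $\mathcal D_j$ of $\Omega$ into boxes whose diameters tend to zero. Let $E_j$ be the conditional expectations. Write
$$[F]=\int\min(|F|,|F|^2).$$
Then $[F_1+F_2]\lesssim[F_1]+[F_2]$, and $[F]\le\|F\|_p^p$ for $1\le p\le2$. Consider three properties.

**(P1)** Let $j\ge i$ and $Q\in\mathcal D_i$. For either sign, the set of $x$ whose arc $\{\gamma_t^{\pm1}(x):|t|\le2^{1-j}\}$ meets both $Q$ and its complement has measure $O(2^{i-j}|Q|)$.

**(P2)** $\|(I-E_{j+l})T_j\|\lesssim2^{-\varepsilon l}$ for $l\ge0$.

**(P3)** For each bounded $f$ on $\Omega$ there are disjoint sets $F_i\subset\Omega$, and a set $X$ with $|X|\lesssim\|f\|_1$, such that the following hold with $\Omega_i=\Omega\setminus\bigcup_{i'<i}F_{i'}$.

(a) $E_i(|f|1_{\Omega_i})\lesssim1$ for $i>j_0$.

(b) $\gamma(x,t)\notin F_i$ whenever $x\in\operatorname{supp}\psi\setminus X$ and $|t|\le2^{1-i}$.

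(c) If $s,N\ge1$, $|h|\le\min(|f|,2^N)1_{\Omega_{j+s}}$, and $S$ is $T_j$ or $A_j$, then
$$[S(h-E_{j+s}h)]\lesssim N^32^{-\varepsilon s}\|h\|_1 .$$

**PROPOSITION 7.1.** *If* (P1)–(P3) *hold, then $T$ and $M$ are of weak type $L\log\log L$.*

*Proof.* Let $\Delta_i=E_i-E_{i-1}$, with the convention $E_i=0$ for $i<j_0$. For $j\ge i$, the function $T_jE_ih$ vanishes at every $x$ whose arc lies in a single box of $\mathcal D_i$. So (P1) gives
$$\|T_jE_ih\|_2^2\lesssim\sum_{Q\in\mathcal D_i}2^{i-j}|Q|\,|h_Q|^2\le2^{i-j}\|h\|_2^2.$$
The same bound holds for $T_j^*$, because $T_j^*1=O(2^{-j})$. Together with (P2), this yields
$$\|\Delta_iT_j\|\lesssim2^{-\varepsilon|i-j|},\qquad\|T_{i+s}E_i\|\lesssim2^{-\varepsilon s}\quad(s\ge0). \tag{7.1}$$
We shall use the expansion
$$\sum_ju_j=\sum_{\mu\in\mathbb Z}\sum_j\Delta_{j+\mu}u_j, \tag{7.2}$$
in which the inner sum is orthogonal.

Put $f_i=f1_{F_i}$, $g=f-\sum f_i$, and $b_i=f_i-E_if_i$. By (a) and martingale convergence, $|g|\lesssim1$, so $\|g\|_2^2\lesssim\|f\|_1$. The function $\tilde g=\sum_{i>j_0}E_i|f_i|$ satisfies
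$$\|\tilde g\|_2^2\le2\sum_{i>j_0}\int E_i|f_i|\cdot E_i\Big(\sum_{i'\ge i}|f_{i'}|\Big)\lesssim\|f\|_1,$$
again by (a).

By (b), outside $X$ we have
$$\mathcal Tf=\mathcal T\Big(g+\sum_{i>j_0}E_if_i\Big)-\sum_{j\ge i>j_0}T_jE_if_i+\sum_{s\ge1}\sum_jT_jb_{j+s}, \tag{7.3}$$
where always $j\le j_1$. The first term has $L^2$ norm $O(\|f\|_1^{1/2})$. So does the second, since by (7.1) and (7.2) its norm is at most a constant times
$$\sum_{s\ge0}\sum_\mu\min(2^{-\varepsilon s},2^{-\varepsilon|\mu|})\Big(\sum_{i>j_0}\|E_if_i\|_2^2\Big)^{1/2}\lesssim\|\tilde g\|_2 .$$

In the third term let $N_s=2^{\varepsilon s/8}$, and split $f_{j+s}$ at height $2^{N_s}$. The large values contribute a function of $L^1$ norm at most a constant times
$$\sum_s\int_{|f|>2^{N_s}}|f|\lesssim\int|f|\log\log(e^e+|f|).$$

Now fix $s$, and put $N=N_s$, $h_j=f_{j+s}1_{\{|f|\le2^N\}}$ and $u_j=T_j(h_j-E_{j+s}h_j)$. Write $u_j=u_j'+u_j''$, where $u_j'=u_j1_{\{|u_j|\le1\}}$. By (c),
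$$\sum_j\big(\|u_j'\|_2^2+\|u_j''\|_1\big)\lesssim N^32^{-\varepsilon s}\|f\|_1. \tag{7.4}$$
The part of (7.2) with $|\mu|\le N/\varepsilon$ is therefore a sum of two functions. One has $L^2$ norm $O(N^{5/2}2^{-\varepsilon s/2}\|f\|_1^{1/2})$, and the other has $L^1$ norm $O(N^42^{-\varepsilon s}\|f\|_1)$. By (7.1), the remaining part has $L^2$ norm at most a constant times
$$2^{-N}\Big(\sum_j\|h_j\|_2^2\Big)^{1/2}\le2^{-N/2}\|f\|_1^{1/2}.$$
All three bounds are summable in $s$. Chebyshev's inequality completes the proof for $T$.

For $M$, let $f\ge0$. Outside $X$,
$$A_jf\le A_j(g+\tilde g)+\sum_{s\ge1}|A_jb_{j+s}|.$$
The first term is controlled by the $L^2$ maximal theorem, and the large values of $f$ are treated as before. For the rest we use (7.4), with $A_j$ in place of $T_j$, together with $\sup_j|u_j|\le(\sum_j|u_j'|^2)^{1/2}+\sum_j|u_j''|$. □

### 8. Curves in $\mathbb R^n$

We prove Theorem 1.3(a). Here $(\mathcal C)$ says that the derivatives of $\Gamma$ at $0$ span $\mathbb R^n$. After a linear change of variables,
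$$\Gamma_\nu(t)=t^{a_\nu}+O(t^{a_\nu+1}),\qquad1\le a_1<\dots<a_n .$$
Let $\Omega=[-1,1)^n$. For $l\ge0$ let $\mathcal D_{j,l}$ be its partition into dyadic boxes with sides $2^{-ja_\nu-l}$, and let $E_{j,l}$ be the conditional expectation. We take $\mathcal D_j=\mathcal D_{j,0}$. Property (P1) is immediate. Since every $a_\nu\ge1$,
$$\mathcal D_{j+s,\,l-s}\ \text{ refines }\ \mathcal D_{j,l}\qquad(0\le s\le l). \tag{8.1}$$

The dilation $x_\nu\mapsto2^{ja_\nu}x_\nu$ turns the boxes of $\mathcal D_{j,l}$ into cubes of side $2^{-l}$. It turns $\Gamma(2^{-j}t)$ into a curve $\Gamma^j(t)$. These curves converge in $C^\infty$ on bounded sets to $(t^{a_1},\dots,t^{a_n})$, which is nondegenerate for $t\ne0$. By Lemma 12.1, (2.2) holds for them uniformly in $j\ge j_0$.

Averaging the definition of $\|\cdot\|_*$ over $|z|\lesssim2^{-l}$ gives
$$\|(I-E_{j,l})S\|_{q\to q}\lesssim2^{-l/q},\qquad S\in\{T_j,\,T_j^*,\,A_j^*\}. \tag{8.2}$$
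The factor $\psi$ is harmless, since its commutator with $E_{j,l}$ has norm $O(2^{-l})$. Property (P2) follows from (8.1), (8.2) and interpolation with $L^1$.

For (P3) we define the $F_i$ in order of increasing $i$. Call $R\in\mathcal D_{i,l}$ *heavy* if
$$\int_{R\cap\Omega_i}|f|>2^l|R|.$$
Let $F_i$ be the part of $\Omega_i$ covered by heavy boxes, with $l\ge0$ arbitrary. The maximal heavy boxes are disjoint.

For $R\in\mathcal D_{i,l}$, the set $R+\Gamma([-2^{1-i},2^{1-i}])$ has measure $O(2^l|R|)$. Indeed, after dilation it lies in an $O(2^{-l})$ neighborhood of a curve of bounded length. Let $X$ be the union of these sets, over all $i$ and all maximal heavy $R$. Then (b) holds, and $|X|\lesssim\sum_i\int_{F_i}|f|\le\|f\|_1$. By construction,
$$E_{i,l}(|f|1_{\Omega_{i+1}})\le2^l\qquad(l\ge0). \tag{8.3}$$
The case $l=0$ gives (a).

Let $h$ be as in (c), and put $b=h-E_{j+s}h$. By (8.1), $E_{j,s}b=0$. Thus
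$$b=\sum_{l\ge s}d_l,\qquad d_l=(E_{j,l+1}-E_{j,l})b.$$
By (8.1) and (8.3) with $i=j+s-1$, we have $E_{j,l}|h|\le2^{l-s+1}$ for $l\ge s$. Also $|E_{j+s}h|\lesssim1$. Hence
$$\|d_l\|_1\lesssim\|h\|_1,\qquad\|d_l\|_\infty\lesssim\min(2^{l-s},2^N). \tag{8.4}$$
Let $p=q/(q-1)$. The dual of (8.2) gives, for $S=T_j$ or $A_j$,
$$\|Sb\|_p\lesssim\sum_{l\ge s}2^{-l/q}\min(2^{l-s},2^N)^{1/q}\|h\|_1^{1/p}\lesssim N2^{-s/q}\|h\|_1^{1/p}.$$
Since $[Sb]\le\|Sb\|_p^p$, this proves (c). Proposition 7.1 now applies. □

### 9. Analytic families in the plane: one scale

We turn to Theorem 1.3(b). Choose analytic coordinates in which $\partial_t\gamma(x,0)=(1,0)$. Then use the increment of the first coordinate, which is $t+O(t^2)$, as the new parameter. This changes $T$ by an operator bounded on $L^1$, and replaces $M$ by a comparable operator. We may therefore assume
$$\gamma(x,t)=(x_1+t,\ x_2+\varphi(x,t)),\qquad\varphi=O(t^2).$$

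Under $(\mathcal C)$ the line $x_2=0$ is not invariant to infinite order [3, Theorem 8.8 and Lemma 9.7]. Hence some derivative of $\varphi$ in $(x_1,t)$, of order $m$ say, is nonzero at the origin. Put
$$\Lambda(x,r)=\sum_{2\le|\alpha|\le m}|\partial^\alpha_{x_1,t}\varphi(x,0)|\,r^{|\alpha|}.$$
For small $x$ and $r$ we have
$$r^m\lesssim\Lambda(x,r)\lesssim r^2,\qquad4\le\frac{\Lambda(x,2r)}{\Lambda(x,r)}\le2^m,\qquad|\varphi(x,t)|\lesssim\Lambda(x,|t|). \tag{9.1}$$
Taylor's formula in $x_1$, and the fact that $\Lambda$ has Lipschitz constant $O(r^2)$ in $x_2$, give
$$\Lambda(y,r)\approx\Lambda(x,r)\quad\text{if }|y_1-x_1|\lesssim r,\quad|y_2-x_2|\lesssim\Lambda(x,r). \tag{9.2}$$

*The partitions.* Let $\Omega=[-c,c)^2$, with $c$ a small power of $2$. Let $\mathcal D_j$ consist of the maximal dyadic rectangles $Q\subset\Omega$ which have width $2^{-j}$, have height at most $\inf_Q\Lambda(\cdot,2^{-j})$, and, when $j>j_0$, lie in a member of $\mathcal D_{j-1}$.

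The height of $Q\in\mathcal D_j$ is comparable to $\Lambda(\cdot,2^{-j})$ on $Q$. This follows by induction, with the same constant, if $Q$ has the height of its parent. Otherwise it follows from maximality and (9.2).

By (9.1) and (9.2), property (P1) holds. Also, parents and children have comparable areas, and each arc with $|t|\le2^{1-j}$ meets $O(1)$ members of $\mathcal D_j$.

*Rescaling.* Write $x=(u,x_2)$ and $y=(v,y_2)$. Let $M_x$ be the curve $\gamma(x,\cdot)$, and let $y(x,v)$ be its point with first coordinate $v$. The relation $y\in M_x$ can be solved as $x_2=G(y,u)$. Put
$$\sigma(y,u)=-G_v/G_{y_2},\qquad\kappa(y,u)=\partial_u\sigma(y,u).$$
Thus $\sigma$ is the slope of $M_x$ at $y$, and $\kappa$ measures the rotational curvature.

Fix $Q\in\mathcal D_j$, let $r=2^{-j}$, and map $Q$ onto $[0,1)^2$ by a translation and a diagonal dilation. We keep the same letters for the rescaled objects; $\kappa$ is merely multiplied by a constant. Let $\mathbb E_l$ denote averaging over dyadic squares of side $2^{-l}$. Members of $\mathcal D_{j+s}$ inside $Q$ now have width $2^{-s}$ and height $O(4^{-s})$. So for some fixed $s_0$,
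$$\mathbb E_sE_{j+s}=\mathbb E_s\qquad(s\ge s_0). \tag{9.3}$$

By (9.1) and Taylor's formula, the rescaled $\varphi$ is $P(x_1,t)+O(r)$. Here $P$ lies in a compact set of nonzero polynomials of degree at most $m$ which are divisible by $t^2$. Errors $O(r)$ are understood in $C^\infty$ on bounded sets. With $\Pi(u,v)=P(u,v-u)$ we get
$$G=y_2-\Pi(u,v)+O(r),\qquad\kappa=\Pi_{uv}(u,v)+O(r). \tag{9.4}$$
Since $\Pi$ and its gradient vanish on the diagonal, $\Pi_{uv}$ also lies in a compact set of nonzero polynomials. Finally, define
$$\kappa^*(y)=\sup_{-2\le u\le3}|\kappa(y,u)|,\qquad d(y,\tilde y)=\sup_{-2\le u\le3}|G(y,u)-G(\tilde y,u)| .$$

**LEMMA 9.1.** *For almost every $y$, uniformly in $y$, $Q$ and $j$,*
$$|\{u\in[-2,3]:|\kappa(y,u)|\le\eta\,\kappa^*(y)\}|\lesssim\eta^c .$$

*Proof.* In the original coordinates expand $\kappa(y,y_1+t)=\sum_ic_i(y)t^i$. The ring of analytic germs is Noetherian, so for some $D$ the germs $c_0,\dots,c_D$ generate the ideal of all the $c_i$. By Krull's intersection theorem, $\sum_{i>D}c_it^{i-D-1}$ lies in the ideal they generate among germs in $(y,t)$. Hence near the origin
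$$\kappa(y,y_1+t)=\sum_{i\le D}c_i(y)\big(t^i+t^{D+1}\rho_i(y,t)\big),$$
with $\rho_i$ analytic.

Replace $t$ by $rt$ and divide by $\max_{i\le D}|c_i(y)|r^i$, which is positive for almost every $y$. The result is within $O(r)$ of a polynomial of degree at most $D$ whose largest coefficient has modulus $1$. Now apply (2.1). □

On functions supported in the unit square, the rescaled $T_j$ or $A_j$ has the form
$$Sh(x)=\int h(y(x,v))\,a(x,v)\,dv,$$
where $a$ has bounded support and uniformly bounded derivatives. Note that $dx\,dv\approx dy\,du$.

**LEMMA 9.2.** *For $0<\eta<1$ one can write $S=S^1+S^2+S^3$, with each term uniformly bounded on $L^1$ and $L^\infty$, so that:*

(a) $\|S^1(I-\mathbb E_l)\|\lesssim\eta^{-C}(1+l)^{1/2}2^{-l/2}$.

(b) $\|S^2\|_{1\to1}\lesssim\eta^c$ *and* $\|S^3\|_{\infty\to\infty}\lesssim\eta^2$.

(c) *Suppose $|h|\le2^N$ with $N\ge1$. Suppose also that $\int_Z|h|\lesssim\eta^2\operatorname{diam}_dZ$ for every set $Z$ lying in a vertical strip of width $\eta^2$. Then*
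$$\|S^3h\|_2^2\lesssim\eta\,(N+\log\eta^{-1})\,\|h\|_1.$$

*Proof.* Let $c$ be small enough for each use of (2.1) below, and put $\delta=\eta^{1+2/c}$. Let $\chi$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Define $S^1,S^2,S^3$ by multiplying $a$ respectively by
$$\chi(\kappa/\delta),\qquad(1-\chi(\kappa/\delta))1_{\{|\kappa|\le\eta\kappa^*\}},\qquad(1-\chi(\kappa/\delta))1_{\{|\kappa|>\eta\kappa^*\}}.$$

(a) Split $S^1$ smoothly into $O(\delta^{-3})$ pieces $R$, each supported in a cube of side $c'\delta$ in the variables $(y,u)$, with $c'$ small. Let $\Theta(y,u,\tilde v)$ be the slope of the chord of $M_x$ from $y$ to $y(x,\tilde v)$, where $x=(u,G(y,u))$. Then
$$R^*Rh(y)=\iint h\big(\tilde v,\ y_2+(\tilde v-v)\Theta\big)\,a_1(y,u,\tilde v)\,du\,d\tilde v .$$
The function $\Theta$ is smooth and equals $\sigma(y,u)$ when $\tilde v=v$. Hence $|\partial_u\Theta|\ge\delta/2$ when $(y,u)$ lies in the cube and $|\tilde v-v|\le c'\delta$.

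Taking $\Theta$ as a variable in place of $u$ shows that $R^*R$ has kernel
$$\frac1{|\tilde v-v|}\ a_2\Big(y,\tilde v,\frac{\tilde y_2-y_2}{\tilde v-v}\Big),$$
where $a_2$ has bounded support and $C^1$ norm $O(\delta^{-C})$. The kernel of $R^*R(I-\mathbb E_l)$ is therefore bounded by a constant times
$$\delta^{-C}\min(|y-\tilde y|^{-1},\ 2^{-l}|y-\tilde y|^{-2}).$$
Schur's test gives $\|R(I-\mathbb E_l)\|^2\lesssim\delta^{-C}(1+l)2^{-l}$, and (a) follows.

(b) The bound for $S^2$ is Lemma 9.1. The integral defining $S^3h(x)$ extends over
$$W_x=\{v\in[0,1]:\ \eta\kappa^*(y(x,v))<|\kappa(y(x,v),u)|\le2\delta\}.$$
Choose $u_1\in[-2,3]$ for which the polynomial $\Pi_{uv}(u_1,\cdot)$ has norm $\gtrsim1$. On $W_x$ we have $|\kappa(y(x,v),u_1)|\le2\delta/\eta$. By (9.4) and (2.1), $|W_x|\lesssim(\delta/\eta)^c=\eta^2$.

(c) By uniform finiteness, applied in the original coordinates with $x,Q,\eta,\delta$ as parameters, $W_x$ has $O(1)$ components. The Cauchy–Schwarz inequality gives
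$$\|S^3h\|_2^2\lesssim\int|h(y)|\iint|h(\tilde y)|\,du\,d\tilde v\ dy. \tag{9.5}$$
Here $x=(u,G(y,u))$, $\tilde y=y(x,\tilde v)$, and $v,\tilde v$ are required to lie in the same component of $W_x$. In particular $|\tilde v-v|\lesssim\eta^2$.

Fix $y$, and let $J=\partial_u\tilde y_2$. Up to sign this is the Jacobian of $(u,\tilde v)\mapsto\tilde y$. Put $D(u')=G(\tilde y,u')-G(y,u')$. Then $D(u)=0$ and $|J|\approx|D'(u)|$. Differentiating $G(\cdot,u')$ along the arc $y^w=y(x,w)$ gives
$$D(u')=\int_v^{\tilde v}G_{y_2}(y^w,u')\,\big[\sigma(y^w,u)-\sigma(y^w,u')\big]\,dw .$$
On this arc $G_{y_2}\approx1$, while $\kappa(y^w,u)$ has constant sign and modulus greater than $\eta\kappa^*(y^w)$. Therefore
$$d(y,\tilde y)\lesssim\Big|\int_v^{\tilde v}\kappa^*(y^w)\,dw\Big|\lesssim\eta^{-1}|D'(u)|\approx\eta^{-1}|J|. \tag{9.6}$$

By (9.4), $J=\Pi_u(u,\tilde v)-\Pi_u(u,v)+O(r)$. So (2.1) applies to $J$ as a function of $(u,\tilde v)$. Let $\varrho_0=(\eta2^{-N})^{1/c}$. The region $|J|\le\varrho_0$ contributes $O(2^N\varrho_0^c)=O(\eta)$ to the inner integral in (9.5).

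On the remaining region, $u$ is a simple zero of $D$. By uniform finiteness, each $\tilde y$ then has $O(1)$ preimages. By (9.6), this region contributes at most a constant times
$$\int_{|\tilde v-v|\lesssim\eta^2}\frac{|h(\tilde y)|\,d\tilde y}{\max(\varrho_0,\ \eta\,d(y,\tilde y))}.$$
Decompose dyadically according to the size of the denominator. There are $O(N+\log\eta^{-1})$ pieces, and by hypothesis each contributes $O(\eta)$. □

### 10. Analytic families in the plane: conclusion

It remains to verify (P2) and (P3). The functions $S(h1_Q)$, $Q\in\mathcal D_j$, have boundedly overlapping supports, and the same is true for the adjoints. So single-scale estimates may be proved one $Q$ at a time.

By Lemma 9.2(a), (b) and interpolation,
$$\|S(I-\mathbb E_l)\|\lesssim\eta^{-C}(1+l)^{1/2}2^{-l/2}+\eta^{c/2}.$$
This is $O(2^{-\varepsilon l})$ for a suitable $\eta$. The rescaled $T_j^*$ is an operator of the same form, with $x$ and $y$ interchanged and with the polynomial $-\Pi(v,u)$. It therefore obeys the same bound. With (9.3), this gives (P2).

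The stopping time is defined in the original coordinates. For a dyadic interval $I$, equip the strip $\{y\in\Omega:y_1\in I\}$ with the pseudometric
$$d_I(y,\tilde y)=\sup_{u\in5I}|G(y,u)-G(\tilde y,u)|.$$
Given $\Omega_i$ and $|I|=2^{-i}$, call an open $d_I$-ball $B$ of radius $\varrho$ *heavy* if
$$\int_{B\cap\Omega_i}|f|>\varrho|I|.$$
Let $F_i$ be the part of $\Omega_i$ covered by heavy balls, as $I$ ranges over the dyadic intervals of length $2^{-i}$.

In each strip the heavy balls have bounded radii. The Vitali lemma, which needs no doubling hypothesis, gives disjoint heavy balls $B(y^\nu,\varrho_\nu)$ whose fivefold dilates cover all heavy balls. If $\gamma(x,t)$ lies in such a dilate and $|t|\le2^{1-i}$, then
$$x_1\in5I,\qquad|x_2-G(y^\nu,x_1)|\le5\varrho_\nu.$$
These $x$ form a set of measure at most $50\varrho_\nu|I|$. Let $X$ be the union of all these sets. Then (P3)(b) holds, and $|X|\le50\sum_i\int_{F_i}|f|\le50\|f\|_1$.

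By construction, every set $Z$ in the strip over a dyadic interval $I$ of length $2^{-i}$ satisfies
$$\int_{Z\cap\Omega_{i+1}}|f|\le|I|\operatorname{diam}_{d_I}Z. \tag{10.1}$$
By (9.4), the $d_I$-diameter of a member of $\mathcal D_i$ is at most a constant times its height. This gives (P3)(a).

Let $h$ be as in (P3)(c). For $s<s_0$ the assertion follows from $L^1$ boundedness, so assume $s\ge s_0$. Restrict $h$ to one $Q\in\mathcal D_j$ and rescale. Since $d_{I'}\le d_I$ when $I'\subset I$, the inequality (10.1) with $i=j+s-1$ gives
$$\int_Z|h|\lesssim\tau\operatorname{diam}_dZ \tag{10.2}$$
whenever $Z$ lies in a vertical strip of width $\tau\ge2^{-s}$.

Put $b=h-E_{j+s}h$ and $d_l=(\mathbb E_{l+1}-\mathbb E_l)b$. By (9.3), $b=\sum_{l\ge s}d_l$. A square of side $2^{-l}$ has $d$-diameter $O(2^{-l})$, so (10.2) shows that the $d_l$ satisfy (8.4).

Apply Lemma 9.2 with $\eta=2^{-\varepsilon's}$, where $\varepsilon'\le1/2$ is so small that $\eta^{-2C}\le2^{s/2}$. Part (a) gives
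$$\|S^1b\|_2^2\lesssim\eta^{-2C}\Big(\sum_{l\ge s}l^{1/2}2^{-l/2}\min(2^{l-s},2^N)^{1/2}\Big)^2\|h\|_1\lesssim N^3s\,2^{-s/2}\|h\|_1 .$$
Part (b) and the bound $|E_{j+s}h|\lesssim1$ give
$$\|S^2b\|_1\lesssim\eta^c\|h\|_1,\qquad\|S^3E_{j+s}h\|_2^2\lesssim\eta^2\|h\|_1 .$$
Finally, (10.2) with $\tau=\eta^2$ is the hypothesis of part (c). Hence
$$\|S^3h\|_2^2\lesssim\eta(N+s)\|h\|_1.$$
Adding these estimates gives $[Sb]\lesssim N^32^{-\varepsilon s}\|h\|_1$. This is (P3)(c), and Theorem 1.3 is proved. □

### 11. Complements and remarks

(1) The results determine exactly which Orlicz classes can be differentiated along a curve.

**COROLLARY 11.1.** *Let $n\ge2$. Let $\Gamma$ be smooth, with $\Gamma(0)=0$ and $\Gamma'(0)\ne0$, and suppose that its derivatives at $0$ span $\mathbb R^n$. The relation*
$$\lim_{r\to0}\frac1{2r}\int_{-r}^rf(x-\Gamma(t))\,dt=f(x)\quad\text{a.e.}$$
*holds for every $f$ with $|f|\phi(|f|)\in L^1_{\rm loc}$ if and only if* (1.2) *holds.*

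*Proof.* The maximal inequality of Theorem 1.3(a) was proved for all bounded $f$, and it extends by monotone convergence. Sufficiency follows because continuous functions are locally dense in $L\log\log L$.

Suppose that (1.2) fails. Normalizing the function in Section 4, we obtain for each large $L$ a function $f_L\ge0$ and a set $Z_L$, both located near the origin, with
$$\|f_L\|_\infty\le2^{CL},\qquad\|f_L\|_1\lesssim|Z_L|/\log L.$$
At each point of $Z_L$, some average of $f_L$ of radius at most $r_L$ exceeds $1$, and $r_L\to0$.

Choose $L_\nu\ge\nu$ with $\phi(\nu2^{CL_\nu})\le4^{-\nu}\log L_\nu$. For each $\nu$ take $\lceil|Z_{L_\nu}|^{-1}\rceil$ translates of $\nu f_{L_\nu}$, the translations being independent and uniformly distributed in $[-2,2]^n$. Let $f$ be the supremum of all these functions. Then $\int f\phi(f)\lesssim\sum\nu4^{-\nu}<\infty$.

For large $\nu$, each $x\in[-1,1]^n$ lies in one of the corresponding translates of $Z_{L_\nu}$ with probability bounded below. By the Borel–Cantelli lemma and Fubini's theorem, the translations can be chosen so that the averages of $f$ have infinite upper limit almost everywhere in $[-1,1]^n$. □

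(2) The map $\gamma$ in Theorem 1.1(b) depends on $\phi$. For $n=2$ it has the same Taylor series as a polynomial map to which Theorem 1.3(b) applies. Thus the endpoint class, unlike condition $(\mathcal C)$, is not determined by the Taylor series of $\gamma$.

(3) We have not determined the endpoint for every real-analytic $\gamma$ in dimensions $n\ge3$. When $\gamma$ has rank $k<n$ and satisfies $(\mathcal C)$, Theorems 1.1 and 1.2 place it between $L\log\log L$ and $L\log L$.

## Part 4. Appendix

### 12. Uniformity in the regularity theorem

**LEMMA 12.1.** *Let $\{\Gamma^j\}$ be bounded in $C^\infty$ and uniformly nondegenerate on a neighborhood of the support of $\chi\in C_0^\infty$. Then $\sup_j\|\Gamma^j_*(\chi\,dt)\|_*<\infty$.*

*Proof.* Fix intervals $I_\nu$ accumulating only at $0$, whose doubles are disjoint and lie in $(0,1/2)$.

Take an arc of some $\Gamma^j$, of parameter length $\ell$, and reparametrize it affinely over $2I_\nu$. Apply the affine map of $\mathbb R^n$ which matches its $n$-jet at the center with that of $(t,\dots,t^n)$. By Taylor's formula, the result tends to $(t,\dots,t^n)$ in $C^\infty(2I_\nu)$ as $\ell\to0$, uniformly in $j$ and in the position of the arc.

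We can therefore fix lengths $\ell_\nu$ so small that the following holds. Any choice of such arcs, one for each $\nu$, can be joined to $(t,\dots,t^n)$ by cutoffs to form a single smooth nondegenerate curve $\tilde\Gamma$ on $[-1,1]$, which agrees with the $\nu$th arc on $I_\nu$.

Suppose the lemma is false. For each $\nu$, split $\chi$ by a partition of unity into pieces supported in intervals of length $\ell_\nu/2$. The number of pieces, their $C^\nu$ norms after reparametrization, and the norms of the affine maps and their inverses are bounded in terms of $\nu$ alone. Hence the affine maps change $\|\cdot\|_*$ by factors bounded independently of $j$. So we can choose $j$ and a piece such that the transplanted amplitude $\chi_\nu\in C_0^\infty(I_\nu)$ satisfies
$$\|\tilde\Gamma_*(\chi_\nu\,dt)\|_*>\nu\,\|\chi_\nu\|_{C^\nu}. \tag{12.1}$$

On the other hand, $\xi\mapsto\|\tilde\Gamma_*(\xi\,dt)\|_*$ is a supremum of continuous seminorms on the Fréchet space of smooth functions supported in $[0,1/2]$. It is finite everywhere by (2.2). By the uniform boundedness principle it is dominated by a multiple of some $C^m$ norm. This contradicts (12.1) for large $\nu$. □
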